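\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\def\To{\longrightarrow}
\def\reg{\operatorname{reg}}
\def\codim{\operatorname{codim}}
\def\Tor{\operatorname{Tor}}
\def\PP{{\mathbb P}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cV{{\mathcal V}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title[Regularity of smooth varieties and its asymptotic slope]{On the Castelnuovo-Mumford regularity \\ of smooth varieties and its asymptotic slope}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $k$ be a field and $R=k[x_0,\ldots,x_r]$. Let $R_+$ be the maximal graded ideal of $R$. The {\it Castelnuovo-Mumford regularity} $\reg(M)$ of a finitely generated graded $R$-module $M$ is the least integer $m$ such that $H^i_{R_+}(M)$ vanishes in degrees $>m-i$ for every $i$. It bounds the degrees of the generators and of all syzygies of $M$.

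Let $I$ be a graded ideal. Cutkosky, Herzog and Trung \cite{CuHT} and Kodiyalam \cite{K} proved that $\reg(I^n)$ is a linear function for large $n$, and Trung and Wang \cite{TW} extended this to all standard graded rings. The function has the form
$$\reg(I^n)=\rho(I)n+e,$$
where $\rho(I)$ is the least $m$ such that $I$ has a reduction generated in degrees $\le m$. The constant $e$ is much less understood than the slope. For ideals generated in one degree it has a geometric interpretation \cite{EH}, \cite{Ha}, \cite{Ch}, but it is hard to estimate. The values of $\reg(I^n)$ for small $n$ can be very irregular \cite{HNT}.

The subject began with the ideal $I$ of a smooth complex variety $X\subset \PP^r$. Suppose that $X$ has codimension $c$ and is cut out by forms of degree $\le a$. Bertram, Ein and Lazarsfeld \cite{BEL} showed that the saturation of $I^n$ has regularity at most $an+(c-1)a$. Ein, H\`a and Lazarsfeld \cite{EHL} proved a similar bound for the saturation degree of $I^n$. In these bounds the constant term is a multiple of the slope.

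The same loss occurs for $n=1$ when one bounds the regularity by the degree $d$ of $X$. The conjecture of Eisenbud and Goto \cite{EG} predicts $\reg(I)\le d-c+1$ for nondegenerate $X$. It holds for curves \cite{GLP} and smooth complex surfaces \cite{L1}, and up to a constant for smooth complex varieties of small dimension \cite{Kw}. It fails for singular varieties \cite{MP}. For smooth complex varieties of arbitrary dimension, the bounds of \cite{BaM}, \cite{BEL} and \cite{KwP} exceed $d$ by a factor of about $\min\{c,\dim X\}$. They rest on Kodaira type vanishing theorems. In positive characteristic the liaison method of \cite{ChU} gives larger factors.

We show that for a smooth variety, in any characteristic, the slope determines the whole function $\reg(I^n)$, from $n=1$ on, up to an error of order $\sqrt d$.

Let $E$ be the exceptional divisor of the blow-up of $\PP^r$ along $X$ and $H$ the pull-back of a hyperplane. Put
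$$s(X):=\min\{s\in{\mathbb R}\ |\ sH-E \text{ is nef}\}.$$
By Cutkosky, Ein and Lazarsfeld \cite{CuEL}, this is the asymptotic slope of the regularity of the saturated powers of $I$. It is computed on curves, and it satisfies $s(X)\le\rho(I)$ and $s(X)\le d$.\medskip

\noindent{\bf Theorem \ref{main}.}
{\it There is a constant $C$, depending only on $r$ and bounded by a polynomial in $r$, with the following property. Let $X\subsetneq\PP^r$ be a smooth equidimensional subscheme of degree $d$ over an arbitrary field and $I$ its ideal. Then for all $n\ge1$,
$$\rho(I)n\le \reg(I^n)\le \rho(I)n+C\sqrt d.$$
Moreover,}
$$s(X)\le\reg(I)\le s(X)+C\sqrt d.$$

In particular, $e\le C\sqrt d$. The order of the error is optimal. Indeed, a complete intersection of two forms of degree $a$ has $s(X)=\rho(I)=a$ and $\reg(I^n)=an+\sqrt d-1$.

The theorem gives $\reg(I)\le d+O(\sqrt d)$ for smooth varieties of any fixed dimension in every characteristic (Corollary \ref{asymptotic}). It gives the Eisenbud-Goto inequality itself for every smooth variety which is cut out by forms of degree at most $d-(C+r)\sqrt d$ (Corollary \ref{exact}). We do not settle the conjecture in the remaining range. The theorem also shows that large regularity is always accounted for by a curve (Corollary \ref{secant}). Earlier results of this kind concern curves of maximal regularity \cite{GLP} and points in the plane \cite{EP}.

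The proof is carried out in characteristic $p$. We first show that a sheaf has small regularity if, on a cover of every subvariety of $\PP^r$, the cohomology of its Frobenius pull-backs is almost annihilated by a form of small degree. This induction is inspired by the work of Hochster and Huneke on absolute integral closures \cite{HH}, by Arapura's Frobenius amplitude \cite{A} and by K\"uronya's asymptotic cohomology \cite{Ku}. The forms come from the refined B\'ezout theorem. It bounds all Chern classes of the normal bundle by $d$, and a locus of codimension two and degree $d$ lies on a hypersurface of degree $O(\sqrt d)$. For subvarieties of $X$ we also use Bogomolov instability, as in Reider's method \cite{Re}, and a count of sections modelled on Minkowski's theorem on successive minima.

\section{Frobenius and regularity}

In this section and the next, $k$ is algebraically closed of characteristic $p>0$ and $q$ runs over the powers of $p$. Varieties are integral and projective. We often write line bundles additively. Tensor products and pull-backs of complexes are derived, and $H^i$ denotes hypercohomology. For a perfect complex $\cC$ we denote by $\cC^{(q)}$ its pull-back under the absolute Frobenius map $F_q$. This operation commutes with all pull-backs. It takes a line bundle $L$ to $qL$ and a section $g$ to $g^q$.

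\begin{Lemma}\label{growth}
Let $V$ be a projective scheme. Let $L_q$ be integral combinations, with coefficients $O(q)$, of finitely many fixed line bundles on $V$.

{\rm (i)} Let $\cC$ be a perfect complex and $\cG$ a bounded complex of coherent sheaves whose support has dimension $\le v$. Then $h^i(\cC^{(q)}\otimes\cG\otimes L_q)=O(q^v)$ for all $i$.

{\rm (ii)} If $V$ is a variety of dimension $v$ and all $L_q$ are nef, then $h^i(L_q)=O(q^{v-1})$ for $i>0$ and $h^0(L_q)=L_q^v/v!+O(q^{v-1})$.
\end{Lemma}

\begin{proof}
(i) For $\cC=\cO_V$ this is the usual estimate \cite[Example 1.2.33]{L2}, obtained by adding or subtracting one very ample divisor at a time. In general we use induction on $v$. By d\'evissage we may assume that $\cC$ is a vector bundle, $V$ is a variety and $\cG=\cO_V$. Choose a birational morphism $\pi:V'\to V$ such that $\pi^*\cC$ has a filtration by line bundles $M_j$. The cone of $\cO_V\to R\pi_*\cO_{V'}$ has support of dimension $<v$, so we may work on $V'$. There $\pi^*\cC^{(q)}$ is filtered by the line bundles $qM_j$.

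(ii) By Fujita's vanishing theorem \cite{Fu} there is a very ample divisor $A$ such that $H^i(A+L)=0$ for all $i>0$ and all nef $L$. Hence $h^i(L_q)\le h^{i-1}((A+L_q)|_A)=O(q^{v-1})$. The last assertion follows from Riemann-Roch.
\end{proof}

A {\it cover} of a variety is a surjective generically finite morphism to it from a normal variety. Let $W$ be a cover of a subvariety of $\PP^r$. We always denote by $\nu:W\to\PP^r$ the induced map, by $w$ the dimension of $W$ and by $H$ the pull-back of a hyperplane. A {\it form of degree $\delta$} on $W$ is a nonzero section of $\delta H$.

After twisting the $k$-structure of the source, $F_q:W\to W$ is a cover. Thus a section of $\cV^{(q)}$ is a section of the bundle $\cV$ on a cover. On this cover $(a/q)L$ makes sense for every line bundle $L$ and every integer $a$. We use the same letter for an object and for its pull-back to a cover.

Let $m$ be an integer. A sequence of integers $\ell_q$ has {\it level $m$} if $\ell_q\ge mq$ and $\ell_q=O(q)$. Let $\cC$ be a perfect complex on $W$. We say that a form $g$ {\it kills $H^i(\cC)$ from level $m$} if, for every sequence of level $m$, the map
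$$g^q: H^i(\cC^{(q)}(\ell_q))\To H^i(\cC^{(q)}(\ell_q+q\deg g))$$
has rank $o(q^w)$. This property passes to multiples of $g$ and to finite direct sums of complexes.

\begin{Lemma}\label{rules}
The following statements hold from any fixed level $m$.

{\rm (i)} Let $\cC'\to\cC\to\cC''\to\cC'[1]$ be a distinguished triangle. If $g'$ kills $H^i(\cC')$ and $g''$ kills $H^i(\cC'')$, then $g'g''$ kills $H^i(\cC)$.

{\rm (ii)} If $g:\cC\to\cC(\deg g)$ factors through $\cC'$ and $g'$ kills $H^i(\cC')$, then $gg'$ kills $H^i(\cC)$.

{\rm (iii)} If $L$ is a line bundle and $L+mH$ is nef, then $1$ kills $H^i(L)$ for all $i>0$.
\end{Lemma}

\begin{proof}
(i) Let $U\subseteq H^i(\cC^{(q)}(\ell_q))$ be the space of all $x$ such that $(g'')^qx$ maps to zero in the cohomology of $\cC''$. It has codimension $o(q^w)$. The space $(g'')^qU$ lies in the image of $H^i(\cC'^{(q)}(\ell_q+q\deg g''))$. Hence $(g'g'')^qU$ has dimension $o(q^w)$.

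For (ii) we pull the factorization back by $F_q$. Part (iii) follows from Lemma \ref{growth}(ii).
\end{proof}

The next criterion will take the place of the vanishing theorems of characteristic zero.

\begin{Proposition}\label{criterion}
Let $\cF$ be a bounded complex of coherent sheaves on $\PP^r$, concentrated in cohomological degrees $\le0$. Let $m$ and $\delta\ge0$ be integers. Assume that every subvariety of positive dimension has a cover on which some form of degree $\le\delta$ kills $H^i(\nu^*\cF)$ from level $m$ for all $i>0$. Then $H^i(\cF(\ell))=0$ for all $i>0$ and $\ell\ge m+r\delta$.
\end{Proposition}

\begin{proof}
We prove by induction on $w$ that
\begin{equation}\label{small}
h^i(\cF^{(q)}\otimes\cG(\ell_q))=o(q^w)\qquad(i>0)
\end{equation}
for every coherent sheaf $\cG$ of dimension $\le w$ and every sequence $\ell_q$ of level $m+w\delta$. If $w=0$, these groups are zero.

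Let $w>0$. By Lemma \ref{growth}(i) we may ignore complexes whose support has dimension $<w$. So we may assume that $\cG=\cO_V$ for a subvariety $V$ of dimension $w$. Let $W$ be the cover of $V$ and $g$ the form given by the assumption, and put $\gamma=\deg g$. For large $a$, a direct sum of copies of $\cO_V(-a)$ maps to $R\nu_*\cO_W$ with a cone of dimension $<w$. Hence it suffices to show that $h^i(\cC^{(q)}(\ell_q))=o(q^w)$, where $\cC=\nu^*\cF$.

Let $D$ be the divisor of $g$. Consider the exact sequence
$$H^i(\cC^{(q)}(\ell_q-q\gamma))\overset{g^q}\To H^i(\cC^{(q)}(\ell_q))\To H^i(\cC^{(q)}\otimes\cO_{qD}(\ell_q)).$$
The first map has rank $o(q^w)$. The sheaf $\cO_{qD}$ is filtered by the sheaves $\cO_D(-j\gamma)$, $0\le j<q$. So the last group has dimension at most
$$\sum_{j=0}^{q-1}h^i\big(\cF^{(q)}\otimes R\nu_*\cO_D(\ell_q-j\gamma)\big).$$
The sheaf $\nu_*\cO_D$ has dimension $\le w-1$, and the higher direct images have dimension $\le w-2$. Choose for each $q$ an index $j_q$ which gives the largest term. The sequence $\ell_q-j_q\gamma$ has level $m+(w-1)\delta$. By induction and Lemma \ref{growth}(i), the largest term is $o(q^{w-1})$. This proves (\ref{small}).

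Now take $\cG=\cO_{\PP^r}$ and $\ell_q=q\ell+q-1$. The monomials of degree $q-1$ give $\binom{q-1+r}{r}$ direct summands $\cO(\ell)$ of $F_{q*}\cO(\ell_q)$. By the projection formula,
$$\binom{q-1+r}{r}\,h^i(\cF(\ell))\le h^i(\cF^{(q)}(\ell_q))=o(q^r).$$
Therefore $h^i(\cF(\ell))=0$.
\end{proof}

\section{Normal bundle and forms of small degree}

Let $X\subset\PP^r$ be smooth of degree $d$ and pure codimension $c\ge2$. Let $\cI$ be its ideal sheaf and $N$ its normal bundle. The bundle $\cN:=N(-1)$ is a quotient of $\cO_X^{r+1}$. We fix an integer $s\ge s(X)$. Then $N^*(s)$ is nef, and so is $\cN^*(s)$. Put
$$\delta:=\lceil 4r\sqrt{cd}\,\rceil.$$
We call a form {\it small} if its degree is at most $\sqrt d$ times a universal polynomial in $r$.

We will verify the assumption of Proposition \ref{criterion} for the following complexes $\cF$. To each of them we attach a {\it weight} $\omega$:
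\begin{equation}\label{list}
\begin{array}{ll}
\cF=\cI, & \omega=1;\\[2pt]
\cF=(\Lambda^jN^*\otimes S^bN^*)[j-2], & \omega=b+2\qquad(2\le j\le c,\ 0\le b<r).
\end{array}
\end{equation}
The complexes in the second line are needed only for the higher powers of $I$. By a {\it tensor functor} we mean one of the functors
$$\Phi(\cV)=\Lambda^i\cV\otimes\Lambda^j\cV\otimes S^b\cV\qquad(0\le i,j,b\le r).$$
Its {\it degree} is $i+j+b\le3r$ and its {\it width} is $\min\{i,1\}+\min\{j,1\}+b$. Suppose that $\cV$ is an extension of a line bundle $L$ by a bundle $\cV'$. Then $\Phi(\cV)$ has a filtration with at most $4(r+1)$ quotients $L^{\otimes a}\otimes\Psi(\cV')$. Here $a$ is at most the width of $\Phi$, and $\Psi$ is a tensor functor of degree $\deg\Phi-a$.

Let $W$ be a cover of a subvariety of $\PP^r$ with $w\ge1$. For a cycle class $\alpha$ of codimension $j\le w$ on $W$ put
$$\la\alpha\ra:=(\alpha\cdot H^{w-j})/H^w,$$
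and put $\la\alpha\ra=0$ if $j>w$. This number does not change on passing to a cover. By the Hodge index theorem, $\la D^2\ra\le0$ for every real divisor $D$ with $\la D\ra=0$. If $P$ is nef, the sequence $\la P^j\ra$ is log-concave, whence $\la P^j\ra\le\la P^2\ra^{j/2}$ for $j\ge2$. These facts hold in any characteristic \cite[Section 1.6]{L2}.

Put $Y=\nu^{-1}(X)$. After a blow-up we may assume that $Y=W$ or that $Y$ is an effective Cartier divisor. We define a globally generated bundle $\cQ$ on $Y$ by $\cQ=\cN$ in the first case and $\cQ=\cN/\cO_Y(Y-H)$ in the second. The following lemma is a form of the refined B\'ezout theorem (see \cite[Section 12.3]{F} and \cite{G}).

\begin{Lemma}\label{bezout}
$\sum_{a\ge0}\la c_a(\cQ)\cap[Y]\ra\le d$, and every term of this sum is non-negative.
\end{Lemma}

\begin{proof}
Let $J$ be the bundle of lines in $\cO_X(-1)\oplus\cO_W(-1)$ over $X\times W$. Put $h=\cO_J(1)$ and $v=\dim J$. Then $h$ is nef and $h^v=d\,H^w$. The difference of the two inclusions into $\cO^{r+1}$ gives $r+1$ sections of $h$ whose zero scheme is a copy of $Y$. Let $E'$ be the exceptional divisor of the blow-up of this copy. Then $h-E'$ is nef. Hence
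$$\sum_{j=0}^{v-1}E'\cdot h^{v-1-j}(h-E')^j=h^v-(h-E')^v\le d\,H^w,$$
and all terms on the left are non-negative.

The copy of $Y$ is a section of the smooth morphism $J\times_WY\to Y$. So it is regularly embedded in $J$. Its normal bundle $N'$ has a filtration with quotients $\cO_Y$, $T_X$ and, if $Y\ne W$, $\cO_Y(Y)$. By the Euler sequence, $c(\cO(-1))c(T_X(-1))c(\cN)=1$. Thus the total Segre class of $N'(-1)$ is $c(\cQ)$. On $E'$ we have $h=H$, and $h-E'$ is the bundle $\cO(1)$ of the bundle of lines in $N'(-1)$. Therefore the nonzero terms on the left are the nonzero numbers among $H^w\la c_a(\cQ)\cap[Y]\ra$, $a\ge0$.
\end{proof}

Next we produce forms which vanish on a subscheme of codimension two.

\begin{Lemma}\label{count}
Let $Y$ be any effective Cartier divisor on $W$. Let $\beta$ be a section of a globally generated line bundle $B$ on $Y$ which is not a zerodivisor, and let $Z$ be its zero scheme. Let $Z'$ be a projective scheme of pure dimension $w-2$ with a morphism to $Z$ which is an isomorphism over the generic points of $Z$. Let $P$ be a globally generated line bundle on $Z'$. Assume that $P+Y$ has a nonzero section on every reduced component of $Z'$ which dominates a component of $Z$. If $\gamma$ is a positive integer with
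$$w(w-1)\,(\gamma H+P)^{w-2}\cdot[Z']<\gamma^wH^w,$$
then on a cover there is a form $g$ of degree $\gamma$ such that $g|_Y$ is a multiple of $\beta$.
\end{Lemma}

\begin{proof}
If $Z$ is empty, in particular if $w=1$, any form will do. Otherwise, the structure sheaf of $F_q^{-1}(Z)$ has a filtration with the $q^2$ quotients $\cO_Z(-iY-jB)$, $0\le i,j<q$. Let $Z'_\alpha$ be the reduced components of $Z'$ which dominate components of $Z$, and let $m_\alpha$ be their multiplicities. On $Z'_\alpha$ the line bundle
$$q(\gamma H+P)-(q\gamma H-iY-jB)=i(P+Y)+(q-i)P+jB$$
has a nonzero section. By Lemma \ref{growth} we get, uniformly in $i$ and $j$,
\begin{align*}
h^0(\cO_Z(q\gamma H-iY-jB))&\le\sum_\alpha m_\alpha h^0\big(Z'_\alpha,q(\gamma H+P)\big)+O(q^{w-3})\\
&\le\frac{q^{w-2}}{(w-2)!}(\gamma H+P)^{w-2}\cdot[Z']+O(q^{w-3}).
\end{align*}
On the other hand, $h^0(W,q\gamma H)=q^w\gamma^wH^w/w!+O(q^{w-1})$. So for large $q$ a nonzero section $g$ of $q\gamma H$ vanishes on $F_q^{-1}(Z)$. It is a form of degree $\gamma$ on the cover $F_q$. Since $F_q^*\beta$ is not a zerodivisor on $F_q^{-1}(Y)=qY$, the restriction of $g$ to $qY$ is a multiple of $F_q^*\beta$.
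\end{proof}

\begin{Proposition}\label{outside}
Let $\cF$ be one of the complexes {\rm(\ref{list})}. Every subvariety of positive dimension which is not contained in $X$ has a cover on which a small form kills $H^i(\nu^*\cF)$ from level $\omega s+3r$ for all $i>0$.
\end{Proposition}

\begin{proof}
Choose a cover $W$ on which $Y=\nu^{-1}(X)$ is a Cartier divisor. Then $sH-Y$ is nef. Let $\psi':\cO_Y^{c-1}\to\cN$ be given by general sections. Let $\psi:\cO_Y^{c-1}\to\cQ$ be the induced map and $\beta=\det\psi$. As these bundles are globally generated, $\beta$ is not a zerodivisor. For the same reason, at the generic points of its zero scheme $Z$ the map $\psi$ has corank one and $\psi'$ has rank $c-1$.

Let $P$ be the hyperplane class of $\PP^{c-2}$. The map $\psi$ defines a general section of the globally generated bundle $\cQ(P)$ on $Y\times\PP^{c-2}$. This section is regular. Its zero scheme $Z'$ maps to $Z$, isomorphically where $\psi$ has corank one. On $Z'$ the composite $\cO(-P)\to\cO^{c-1}\to\cN$ takes values in $\cO(Y-H)$, and it is nonzero over the generic points of $Z$. So $P+Y-H$, and hence $P+Y$, has the sections required in Lemma \ref{count}. The class of $Z'$ is $c_{c-1}(\cQ(P))$. By Lemma \ref{bezout} and $\delta\ge r$,
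$$\frac{(\delta H+P)^{w-2}\cdot[Z']}{H^w}=\sum_a\binom{w-2}{a}\delta^{w-2-a}\la c_{a+1}(\cQ)\cap[Y]\ra\le d\,\delta^{w-2}.$$
Since $w(w-1)d<\delta^2$, on a cover there is a form $g$ of degree $\delta$ such that $g|_Y$ is a multiple of $\det\psi$. Multiplication by $g$ on $\cQ^*$ then factors through $\psi^*:\cQ^*\to\cO_Y^{c-1}$.

Locally, $\nu^*\cO_X$ is the Koszul complex of the sequence $y,0,\ldots,0$, where $y$ is an equation of $Y$. Its $i$th homology sheaf is $\Lambda^i(\cQ^*(-1))$. Moreover, $N^*|_Y$ is an extension of $\cO_Y(-Y)$ by $\cQ^*(-1)$. Therefore $\nu^*\cF$ is an iterated extension of $O(r^2)$ complexes. One of them is $\cO_W(-Y)$ if $\cF=\cI$, and the others have the form
$$\cO_Y(-aY)\otimes\Psi(\cQ^*(-1))[t]\qquad(t\ge0,\ 0\le a\le\omega-1),$$
where $\Psi$ is a tensor functor. Let $u$ be the degree of $\Psi$. On such a complex, $g^u$ factors through a direct sum of copies of $\cO_Y(-aY-uH)[t]$. The sheaf $\cO_Y(-aY-uH)$ is the cone of the map
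$$\cO_W(-(a+1)Y-uH)\To\cO_W(-aY-uH).$$
Both line bundles become nef after adding $(\omega s+3r)H$. By Lemma \ref{rules}, a power of $g$ with exponent $O(r^3)$ has the required property.
\end{proof}

On subvarieties of $X$ we have to split the normal bundle approximately. The next lemma may be viewed as a substitute for the splitting of vector bundles on the projective line.

\begin{Lemma}\label{minima}
Let $\cE$ be a globally generated bundle of rank $\kappa$ on $W$ with determinant $B$. Let $D$ be a globally generated line bundle and $T\ge0$ a real number. Assume that
$$\la B\ra=T\la D\ra,\qquad w^2\la(B+TD)^2\ra\le\delta^2.$$
Then there are rational numbers $t_1,\ldots,t_\kappa\ge0$ with $\sum t_i\le T$ and a cover with the following properties. The $t_iD$ are globally generated line bundles, and there is a form $g$ of degree $(\kappa+1)\delta$ such that multiplication by $g$ on $\cE^*$ factors through $\bigoplus_i\cO(\kappa\delta H-t_iD)$.
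\end{Lemma}

\begin{proof}
We have $\la(B+TD)^j\ra\le(\delta/w)^j$ for $j\ge2$, and $(1+1/w)^w-2<3/4$. Expanding by the binomial theorem we get, both for $P=B$ and for $P=TD$,
\begin{equation}\label{expand}
\la(\delta H+B+TD)^w\ra-\la(\delta H+P)^w\ra\le w\delta^{w-1}\la B\ra+\tfrac34\delta^w.
\end{equation}

A general choice of $\kappa+1$ sections generates $\cE$ outside a set of codimension two. So there is a complex
$$0\To\cE^*\To\cO^{\kappa+1}\To\cO(B)\To0$$
which is exact outside this set, as are its Frobenius pull-backs. Represent $D$ and $H$ by effective divisors, and let $K$ be the function field of $W$. Fix $q$. For $a\ge0$ put
$$L_a=aD+q\delta H,\qquad \Gamma_a=H^0(L_a)\subset K,\qquad V_a=H^0\big((\cE^*)^{(q)}\otimes L_a\big),$$
and put $\Gamma_{-1}=0$, $V_{-1}=0$. Since $W$ is normal, $V_a$ is the kernel of $\Gamma_a^{\kappa+1}\to H^0(L_a+qB)$. It is the intersection of $\Gamma_a^{\kappa+1}$ with a hyperplane of $K^{\kappa+1}$ which does not depend on $a$. Let $\kappa_a$ be the dimension of $KV_a$ over $K$. We claim that
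\begin{equation}\label{jump}
\dim V_a/V_{a-1}\le\kappa_a\dim\Gamma_a/\Gamma_{a-1}.
\end{equation}
Indeed, let $\phi:k^{\kappa+1}\to k^{\kappa_a}$ be a general linear map. It is injective on $KV_a$. For each generic point $\eta$ of $D$, the ring $\cO_\eta$ is a discrete valuation ring, so $KV_a\cap\cO_\eta^{\kappa+1}$ is a direct summand of $\cO_\eta^{\kappa+1}$. Hence $\phi$ maps it isomorphically onto $\cO_\eta^{\kappa_a}$. It follows that an element $x\in V_a$ with $\phi(x)\in\Gamma_{a-1}^{\kappa_a}$ lies in $V_{a-1}$. This proves (\ref{jump}).

Put $A=\lfloor qT\rfloor$. For $i=1,\ldots,\kappa$ let $a_i$ be the least $a\le A$ with $\kappa_a\ge i$. If there is no such $a$, put $a_i=A+1$. Summing (\ref{jump}) we obtain
$$(\kappa+1)\dim\Gamma_A-h^0(L_A+qB)\le\dim V_A\le\sum_{i=1}^\kappa(\dim\Gamma_A-\dim\Gamma_{a_i-1}).$$
Thus $\sum_i\dim\Gamma_{a_i-1}\le h^0(L_A+qB)-h^0(L_A)$. Multiply this by $w!/(q^wH^w)$. By Lemma \ref{growth}(ii) and (\ref{expand}),
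$$\sum_{a_i>0}\Big(\delta^w+w\delta^{w-1}\frac{a_i}{q}\la D\ra\Big)\le w\delta^{w-1}T\la D\ra+\tfrac34\delta^w+o(1).$$
Fix a large $q$. Then either all $a_i$ are zero or $\sum a_i<qT$. In both cases $a_i\le A$ for all $i$. So we can choose elements of $V_{a_1},\ldots,V_{a_\kappa}$ which are linearly independent over $K$.

Put $t_i=a_i/q$ and $t=\sum t_i\le T$. On the cover $F_q$ the chosen elements give an injective map
$$\alpha:\bigoplus_i\cO(-\delta H-t_iD)\To\cE^*.$$
Its determinant is a nonzero section of $\kappa\delta H+tD-B$. By (\ref{expand}),
$$w\la(\delta H+B)^{w-1}\cdot tD\ra\le w\delta^{w-1}\la B\ra+\tfrac34\delta^w<\la(\delta H+B)^w\ra.$$
Siu's criterion \cite[Theorem 2.2.15]{L2} says that a difference $P-P'$ of nef divisors is big if $P^w>wP^{w-1}\cdot P'$. So $\delta H+B-tD$ is big, and on a further Frobenius cover it has a nonzero section $h$. Put $g=h\det\alpha$. Multiplication by $g$ is the composite of $h\operatorname{adj}(\alpha)$ and $\alpha$, which is the required factorization.
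\end{proof}

If the determinant of $\cN$ has large self-intersection, we first split off a line bundle. For this we use two theorems of Langer \cite[Theorems 2.7 and 3.2]{La}. Let $W$ be smooth, and define slopes by nef divisors $P_1,\ldots,P_{w-1}$ whose product is numerically nontrivial. Then some Frobenius pull-back of any vector bundle has a Harder-Narasimhan filtration with strongly semistable quotients. Moreover, a strongly semistable torsion-free sheaf of rank $\kappa$ satisfies Bogomolov's inequality $(2\kappa c_2-(\kappa-1)c_1^2)P_2\cdots P_{w-1}\ge0$.

\begin{Lemma}\label{unstable}
Let $W$ be a cover of a subvariety of $X$ and $D=\det\cN$. Assume that $\la D^2\ra\ge4cd$. Then on a cover there is an exact sequence of vector bundles
$$0\To\cO(A)\To\cN\To\cE\To0$$
such that $B=\det\cE$ and $T=\la B\ra/\la D\ra$ satisfy $T\le1/c$ and $\la(B+TD)^2\ra\le4d$.
\end{Lemma}

\begin{proof}
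The assumption implies $w\ge2$ and $\la D\ra>0$. By de Jong's theorem \cite{dJ} we may assume that $W$ is smooth. Define slopes by $D,H,\ldots,H$. After passing to a Frobenius cover, the Harder-Narasimhan quotients of $\cN$ are strongly semistable. Let $\kappa_i$ be their ranks and $D_i$ their first Chern classes. Put $\lambda_i=\la D_iD\ra/(\kappa_i\la D^2\ra)$. Then $\lambda_1>\lambda_2>\cdots$ and $\sum\kappa_i\lambda_i=1$. All $\lambda_i$ are non-negative because $\cN$ is globally generated. By Lemma \ref{bezout}, Bogomolov's inequality and the Hodge index theorem,
$$\la D^2\ra-2d\le\la c_1(\cN)^2-2c_2(\cN)\ra\le\sum_i\frac{\la D_i^2\ra}{\kappa_i}\le\la D^2\ra\sum_i\kappa_i\lambda_i^2\le\lambda_1\la D^2\ra.$$
Hence $\lambda_1>1/2$ and $\kappa_1=1$.

After a blow-up, the saturation of the subsheaf $\cO(D_1)$ is a line subbundle $\cO(A)$ of $\cN$, and $A-D_1$ is effective. The divisor $B=D-A$ is nef and
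$$\la BD\ra\le(1-\lambda_1)\la D^2\ra\le2d.$$
Since $\la B-TD\ra=0$, we have $\la(B-TD)^2\ra\le0$. This gives $T^2\la D^2\ra\le2T\la BD\ra\le4Td$, so that $T\le1/c$. It also gives $\la(B+TD)^2\ra\le4T\la BD\ra\le4d$.
\end{proof}

\begin{Proposition}\label{inside}
Let $\cF$ be one of the complexes {\rm(\ref{list})}. Every subvariety of $X$ of positive dimension has a cover on which a small form kills $H^i(\nu^*\cF)$ from level $\omega s+3r$ for all $i>0$.
\end{Proposition}

\begin{proof}
The $i$th homology sheaf of $\nu^*\cO_X$ is now $\Lambda^iN^*$. Hence $\nu^*\cF$ is an iterated extension of at most $r+1$ complexes $\Phi(\cN^*)(-u)[t]$, where $\Phi$ is a tensor functor of degree $u$. If $\cF=\cI$, then $\Phi=\Lambda^i$ and $t=i-1\ge0$. Otherwise $\Phi=\Lambda^i\otimes\Lambda^j\otimes S^b$ and $t=i+j-2$. In all cases the width of $\Phi$ is at most $\omega$, and $u=\omega$ if $t=0$. So it suffices to find, on one cover, small forms which kill from level $\omega s$
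\begin{itemize}
\item[(a)] $H^i(\Phi(\cN^*))$ for $i\ge2$, when $\Phi$ has width $\le\omega$;
\item[(b)] $H^1(\Phi(\cN^*))$, when $\Phi$ has degree $\omega$.
\end{itemize}

We begin with the choice of the cover. Put $D=\det\cN$. If $\la D^2\ra\ge4cd$, take $A$, $\cE$ and $T$ from Lemma \ref{unstable}. If $\la D^2\ra<4cd$, put $A=0$, $\cE=\cN$ and $T=1$. In both cases $\la(\det\cE+TD)^2\ra\le16cd$. Thus Lemma \ref{minima} gives numbers $t_i$ and a small form $g$.

The line bundle $G=3r\sum t_iD$ is globally generated and satisfies $w(w-1)\la G^2\ra<(3r\delta)^2$. Let $Y$ be the divisor of a general section of $G$, and let $\beta$ be the restriction to $Y$ of a second general section. Apply Lemma \ref{count} with $Z'=Z$ and $P=0$. We get a form $g'$ of degree $3r\delta$ such that $g'|_Y$ is a multiple of $\beta$. Finally we blow up so that the images $M_i$ of the maps $\cE^*\to\cO(\kappa\delta H-t_iD)$ are line bundles. All these data are preserved by the successive covers.

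Since $\cN^*(s)$ is nef, so are $sH-A$ and $csH-D$. The bundle $\Phi(\cN^*)$ has a filtration with at most $4(r+1)$ quotients $\cO(-aA)\otimes\Psi(\cE^*)$, where $a\le\omega$ and $\deg\Psi=u-a$. On such a quotient, $g^{u-a}$ factors through a direct sum of line bundles
\begin{equation}\label{pieces}
\cO(lH-aA-\theta D),\qquad l\ge0,\quad 0\le\theta\le(u-a)\textstyle\sum t_i.
\end{equation}

(a) Each bundle (\ref{pieces}) can be written as $\cO(L-G)$ with $L+\omega sH$ nef. There is a distinguished triangle
$$\cO_Y(L)[-1]\To\cO(L-G)\To\cO(L)\To\cO_Y(L).$$
On $\cO_Y(L)$, multiplication by $g'$ factors through $\cO_Y(L+G)$. This sheaf is the cone of $\cO(L)\to\cO(L+G)$. By Lemma \ref{rules}, $g'$ kills $H^i(\cO_Y(L))$ for $i\ge1$, and therefore $H^i(\cO(L-G))$ for $i\ge2$. By the same lemma, $(g^ug')^{4(r+1)}$ kills $H^i(\Phi(\cN^*))$ for $i\ge2$.

(b) Here $u=\omega$. Suppose first that $\la D^2\ra\ge4cd$. Then $\theta\le(\omega-a)/c$ in (\ref{pieces}), so all these line bundles become nef after adding $\omega sH$. Hence $g^{4(r+1)\omega}$ kills $H^1(\Phi(\cN^*))$. Now suppose that $\la D^2\ra<4cd$. Then the $M_i$ are quotients of $\cN^*$, so the $M_i+sH$ are nef. Multiplication by $g^\omega$ on $\Phi(\cN^*)$ factors through $\Phi(\bigoplus M_i)$. This is a direct sum of line bundles which become nef after adding $\omega sH$. Hence $g^\omega$ kills $H^1(\Phi(\cN^*))$.
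\end{proof}

\section{Regularity of powers}

From now on $k$ is an arbitrary field. Extension of the base field changes neither $\reg(I^n)$ nor the slopes $\rho(I)$ and $s(X)$. So we assume in the proofs that $k$ is algebraically closed. We keep the notation $\cI$ and $N$. The preceding sections give the following vanishing theorem.

\begin{Proposition}\label{vanishing}
There is a constant $C_0$, depending only on $r$ and bounded by a polynomial in $r$, with the following property. Let $X\subset\PP^r$ be smooth of degree $d$ and pure codimension $\ge2$, and let $s\ge s(X)$ be an integer. Then

{\rm (i)} $H^i(\cI(m))=0$ for $i\ge1$ and $m\ge s+C_0\sqrt d$;

{\rm (ii)} $H^i(\Lambda^jN^*\otimes S^bN^*\otimes\cO(m))=0$ for $j\ge2$, $0\le b<r$, $i\ge j-1$ and $m\ge(b+2)s+C_0\sqrt d$.
\end{Proposition}

\begin{proof}
In positive characteristic this follows from Propositions \ref{criterion}, \ref{outside} and \ref{inside}.

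Let the characteristic be zero. The divisor $(s+1)H-E$ is ample, since $sH-E$ is nef and $s'H-E$ is ample for large $s'$. Spread $X$ out to a smooth family over a finitely generated subring of $k$. The blow-up commutes with passage to the fibers, and ampleness is an open condition. So some closed fiber $X'$ satisfies $s(X')\le s+1$. Apply the proposition to $X'$ and $s+1$. By semicontinuity we get (i) and (ii) for $X$, with $C_0$ increased by $r+1$.
\end{proof}

We can now prove the main theorem.

\begin{Theorem}\label{main}
There is a constant $C$, depending only on $r$ and bounded by a polynomial in $r$, with the following property. Let $X\subsetneq\PP^r$ be a smooth equidimensional subscheme of degree $d$ over an arbitrary field and $I$ its ideal. Then for all $n\ge1$,
$$\rho(I)n\le \reg(I^n)\le \rho(I)n+C\sqrt d.$$
Moreover,
$$s(X)\le\reg(I)\le s(X)+C\sqrt d.$$
\end{Theorem}

\begin{proof}
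If $X$ is a hypersurface, then $\reg(I^n)=dn$ and $s(X)=\rho(I)=d$. So assume that $\codim X\ge2$, and put $\rho=\rho(I)$. On the blow-up, every reduction of $I$ generates $\cO(-E)$. Hence the forms of $I_\rho$ generate the line bundle $L=\rho H-E$, and $s(X)\le\rho$. The inequality $\rho n\le\reg(I^n)$ follows from \cite[Proposition 1.3 and Lemma 3.1]{TW}. This proves both lower bounds.

Put $\epsilon=\lceil C_0\sqrt d\,\rceil+r$. By Proposition \ref{vanishing}(i),
$$\reg(I)\le\lceil s(X)\rceil+\epsilon\le\rho+\epsilon.$$
It remains to bound $\reg(I^n)$. Call a pair $(n,m)$ {\it good} if $H^i(\cI^n(m))=0$ for $i>0$ and $H^0(\cI^n(m))=(I^n)_m$.

We show first that $(n,m)$ is good for $1\le n\le r+1$ and $m\ge n(\rho+\epsilon+r)$. This is clear for $n=1$. Let $n=a+1$ with $1\le a\le r$, and put $T_j^a={\mathcal T}or_j(\cO_X,\cI^a)$. The natural maps $T_j^a\to T_j^{a-1}$ are zero. Indeed, locally they arise by flat base change from the maximal graded ideal ${\mathfrak n}$ of a polynomial ring, and $\Tor_j(k,{\mathfrak n}^a)$ is concentrated in degree $a+j$. Since $\cI^{a-1}/\cI^a=S^{a-1}N^*$, we obtain exact sequences
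$$0\To T_{j+1}^{a-1}\To\Lambda^{j+1}N^*\otimes S^{a-1}N^*\To T_j^a\To0.$$
Define $\cC$ by the distinguished triangle
$$\cC\To\cI\otimes^{\bf L}\cI^a\To\cI^{a+1}\To\cC[1].$$
It is an iterated extension of the complexes $T_j^a[j-1]$, $j\ge1$. By the above sequences it is an iterated extension of complexes $(\Lambda^jN^*\otimes S^bN^*)[j-2]$ with $j\ge2$ and $b\le a-1$. Proposition \ref{vanishing}(ii) with $s=\rho$ gives $H^i(\cC(m))=0$ for $i>0$. Hence the maps
$$H^i(\cI\otimes^{\bf L}\cI^a(m))\To H^i(\cI^{a+1}(m))$$
are surjective for all $i\ge0$.

Put $m_1=\rho+\epsilon$. Since $\cI$ is $m_1$-regular, it has a resolution whose $j$th term is a direct sum of copies of $\cO(-m_1-j)$, $0\le j\le r$, and whose $0$th term is $I_{m_1}\otimes\cO(-m_1)$. By induction, all pairs $(a,m-m_1-j)$ are good. Therefore $\cI\otimes^{\bf L}\cI^a(m)$ has no cohomology in positive degrees, and its $H^0$ is a quotient of $I_{m_1}\otimes(I^a)_{m-m_1}$. So $(a+1,m)$ is good.

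Now put $e_0=(r+1)(\epsilon+r)$ and let $l\ge e_0$. We claim that $(n,\rho n+l)$ is good for all $n\ge1$. We have just seen this for $n\le r+1$. Since $X$ is smooth, the cohomology of $\cI^n(\rho n+l)$ is that of $nL+lH$ on the blow-up. Choose $r+1$ forms in $I_\rho$ which generate $L$. Their Koszul complex gives a resolution of $nL+lH$ by direct sums of the line bundles $(n-j)L+lH$, $1\le j\le r+1$. For $n\ge r+2$ these have no higher cohomology, by induction. Hence neither has $nL+lH$, and
$$H^0(nL+lH)=I_\rho\cdot H^0((n-1)L+lH)\subseteq I^n.$$
This proves the claim.

The claim says that all local cohomology modules $H^i_{R_+}(I^n)$ vanish in degrees $\ge\rho n+e_0$. Therefore $\reg(I^n)\le\rho n+e_0+r$ for all $n\ge1$.
\end{proof}

A smooth equidimensional scheme of degree $d$ is cut out scheme-theoretically by cones of degree $\le d$, in any characteristic \cite{Mu}. Hence $s(X)\le d$, and we obtain the leading term of the Eisenbud-Goto conjecture.

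\begin{Corollary}\label{asymptotic}
Let $X$ and $I$ be as in Theorem \ref{main}. Then
$$\reg(I)\le d+C'\sqrt d,$$
where $C'$ depends only on $\dim X$ and is bounded by a polynomial in $\dim X$.
\end{Corollary}

\begin{proof}
If $r>2\dim X+1$, a general projection embeds $X$ in $\PP^{2\dim X+1}$. This does not change $d$ or the cohomology of $\cO_X(m)$, and it can only shrink the space of sections of $\cO_X(m)$ which come from forms. So the regularity does not decrease. Thus we may assume that $r\le2\dim X+1$ and apply Theorem \ref{main}.
\end{proof}

\begin{Corollary}\label{exact}
Let $X$ and $I$ be as in Theorem \ref{main}. Assume that $s(X)\le d-(C+r)\sqrt d$. This holds, for instance, if $X$ is cut out scheme-theoretically by forms of degree at most $d-(C+r)\sqrt d$. Then
$$\reg(I)\le d-\codim X.$$
\end{Corollary}

\begin{proof}
Theorem \ref{main} gives $\reg(I)\le d-r\sqrt d\le d-r$.
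\end{proof}

A line which meets $X$ in a finite scheme of length $l$ forces $\reg(I)\ge l$. The last corollary is a converse, in which curves of any degree are allowed.

\begin{Corollary}\label{secant}
Let $X$ and $I$ be as in Theorem \ref{main}, with $k$ algebraically closed. Assume that $\reg(I)>\sigma+C\sqrt d$ for some real number $\sigma\ge0$. Then there is an integral curve $\Gamma\subseteq\PP^r$ with one of the following properties.

{\rm (i)} $\Gamma\not\subseteq X$, and $X$ cuts out a divisor of degree $>\sigma\deg\Gamma$ on the normalization of $\Gamma$.

{\rm (ii)} $\Gamma\subseteq X$, and on some finite cover of $\Gamma$ the normal bundle of $X$ has a line subbundle of degree $>\sigma\deg H$.
\end{Corollary}

\begin{proof}
By Theorem \ref{main} we have $\sigma<s(X)$. So the blow-up contains a curve on which $\sigma H-E$ has negative degree. Its image $\Gamma$ in $\PP^r$ is a curve because $-E$ is relatively ample. We get (i) if the curve does not lie in $E$. If it does, we get (ii) because $\cO_E(E)$ is a line subbundle of the pull-back of $N$.
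\end{proof}

For a set $X$ of $d$ points only (i) can occur. Thus there is always a curve whose multiplicities at these points add up to more than $\reg(I)-C\sqrt d-1$ times its degree.

\end{document}
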